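\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Ybar}{\overline Y}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\paragraph{Proof}}{\hfill$\square$\par\medskip}
\newenvironment{pfthm}{\paragraph{Proof of main theorem}}{\hfill$\square$\par\medskip}

\title{General elephants of Fano $3$-folds\\with terminal singularities}
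\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove Reid's general elephant conjecture for every Fano $3$-fold $X$ with terminal singularities and $h^0(-K_X)\ge2$: the general anticanonical divisor is a K3 surface with Du Val singularities. There is no restriction on the Picard rank or the basket, and the bound on $h^0(-K_X)$ is sharp. It follows that every such $3$-fold is an extension of a polarised K3 surface.
\end{abstract}

\section{Introduction}
Let $X$ be a \emph{Fano $3$-fold}, by which we mean a complex projective $3$-fold with terminal singularities and $-K_X$ ample. An \emph{elephant} of $X$ is a member $S$ of $|{-}K_X|$. If $S$ has only Du Val singularities then it is a K3 surface, polarised by the Weil divisor $A=-K_X|_S$, and the two graded rings are related by
\[R(S,A)=R(X,-K_X)/(x),\]
where $x$ is the equation of $S$. Much of the explicit study of Fano $3$-folds runs in the opposite direction, starting from the K3 surface and trying to extend it. This is the programme of Alt{\i}nok, Brown and Reid \cite{ABR}, and Coughlan's extension of symmetric determinantal quartics \cite{Co} is an instance of it. It can only reach those $3$-folds which have a K3 elephant. We show that there is one as soon as the anticanonical system moves.

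\begin{mainthm}\label{thm!main}
Let $X$ be a Fano $3$-fold with terminal singularities.

\noindent(I)\quad If $h^0(X,-K_X)\ge2$, then the general member of $|{-}K_X|$ is a K3 surface with at worst Du Val singularities.

\noindent(II)\quad If $h^0(X,-K_X)=1$, then the unique member of $|{-}K_X|$ is irreducible and reduced.
\end{mainthm}

Part (I) is Reid's \emph{general elephant conjecture} for these $3$-folds; see \cite{YPG} and \cite[\S3]{Pr}. It was proved by Shokurov \cite{Sh} when $X$ is smooth and by Reid \cite{R83} when $X$ is Gorenstein. Takagi \cite{T1} obtained it from his classification for prime $X$ with $h^0(-K_X)\ge4$ whose non-Gorenstein points are of type $\frac12(1,1,1)$. For arbitrary terminal singularities, the earlier approaches replace $X$ by another variety. Alexeev \cite{Al} finds a K3 elephant on a birational model when $|{-}K_X|$ moves enough. Sano \cite{Sa} finds one on a deformation, provided that some elephant has isolated singularities. Our theorem applies to $X$ itself, which need not be $\QQ$-factorial or general in its family. The conclusion of (I) can fail when $h^0(-K_X)=1$, and also when $X$ has canonical singularities; see Remark~\ref{rmk!sharp}.

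The proof is in Section~\ref{sec!K3}. Its main tool is the integer
\[\psi(D)=\chi(\Oh(D))-\chi(\Oh(D+K)),\]
which obeys the Riemann--Roch formula of a K3 elephant whether or not there is one. The new ingredient is that $\psi$ \emph{cannot increase under a flip}. This lets us estimate $\psi$ by running a minimal model program, and the familiar count of sections for a reducible curve on a K3 surface then shows that the general elephant is irreducible. If this elephant moved and had worse than Du Val singularities, we could blow up and obtain a second Fano $3$-fold whose general elephant is reducible.

Results which assume a K3 elephant now become unconditional. For example:

\begin{cor}\label{cor!main}
Let $X$ be a Fano $3$-fold with $h^0(-K_X)\ge2$ and basket $\{\frac1r(1,a,r-a)\}$.
\begin{enumerate}
\item $R(X,-K_X)$ is an extension, by one variable of degree $1$, of the graded ring of a polarised K3 surface with Du Val singularities.
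\item The basket satisfies $\sum(r-1)\le19$.
\item If $X$ is $\QQ$-factorial and not Gorenstein, and every Weil divisor is numerically an integer multiple of $K_X$, then $h^0(-K_X)\le10$.
\end{enumerate}
\end{cor}

We deduce this in Section~\ref{sec!applications}, using theorems of Sano \cite{Sa} and Takagi \cite{T2}. To indicate the scope of the hypothesis, $34759$ of the $39550$ candidate Hilbert series in the Graded Ring Database have $h^0(-K_X)\ge2$; see \cite[Table~1]{BKR}.

\section{Riemann--Roch without an elephant}\label{sec!RR}
This section gathers the properties of $\psi$ which follow from standard theory. Throughout, $Y$ is a projective $3$-fold with $\QQ$-factorial terminal singularities and $\chi(\Oh_Y)=1$. We write $K=K_Y$ and $H=-K_Y$, and abbreviate $\chi(\Oh_Y(D))$ to $\chi(D)$. Divisors are integral Weil divisors unless stated otherwise.

On a klt variety the sheaf of a $\QQ$-Cartier Weil divisor is Cohen--Macaulay and satisfies Serre duality \cite[5.25, 5.27]{KM98}, as well as Kawamata--Viehweg vanishing. In particular $\chi(D)=-\chi(K-D)$, so that
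\begin{equation}\label{eq!psi}
\psi(D)=\chi(D)-\chi(D+K)=\chi(D)+\chi(-D)=\chi(-D)-\chi(K-D).
\end{equation}

\subsection{Sums of divisors}
\begin{lem}\label{lem!sum}
If $D_1$, $D_2$ are divisors on $Y$ with $H\cdot D_1\cdot D_2>0$, then
\[\psi(D_1+D_2)\ge\psi(D_1)+\psi(D_2)-1.\]
\end{lem}
\begin{pf}
Near any point of $Y$, a divisor $D$ is linearly equivalent to a multiple of $K$ \cite[Corollary~5.2]{Ka}. Thus at each point $Q=\frac1r(1,a,r-a)$ of the basket, $D$ has a type $i=i_Q(D)\in\ZZ/r$, which is additive in $D$ and has $i_Q(K)=1$. Let $b$ be the inverse of $a$ modulo $r$, and put $q(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part of $x$. Reid's formula \cite[Theorem~10.2]{YPG} reads
\[\chi(D)=1+\frac{D(D-K)(2D-K)}{12}+\frac{D\cdot c_2}{12}
+\sum_Q\Bigl(-i\,\frac{r^2-1}{12r}+\frac r2\sum_{j=0}^{i-1}q\Bigl(\frac{bj}r\Bigr)\Bigr).\]
The term in brackets depends only on $i$ modulo $r$. Subtract the same formula for $D+K$, and determine the constant term from $\psi(0)=2$. This gives
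\[\psi(D)=2+\frac12H\cdot D^2-\sum_Q\frac r2\,q\Bigl(\frac{b\,i_Q(D)}r\Bigr).\]

The function $q$ is subadditive. Indeed, for $0\le x,y<1$, the difference $q(x)+q(y)-q(x+y)$ is $2xy$ if $x+y\le1$, and $2(1-x)(1-y)$ otherwise. Therefore
\[\psi(D_1+D_2)\ge\psi(D_1)+\psi(D_2)-2+H\cdot D_1\cdot D_2,\]
and the lemma follows because $\psi$ takes integer values.
\end{pf}

\subsection{Divisorial contractions}
\begin{lem}\label{lem!div}
Let $f\colon Y\to V$ be the contraction of a $K$-negative extremal ray, with exceptional divisor $E$.
\begin{enumerate}
\item If a divisor $D$ has the form $f^*D_V+\mu E$, where $D_V=f_*D$ and $0\le\mu<1$, then $\psi(D)\ge\psi(D_V)$.
\item $\psi(E)\ge1$.
\end{enumerate}
\end{lem}
\begin{pf}
We treat both parts together, taking $D=E$, $D_V=0$ and $\mu=1$ in the second. Since $-D$ and $-K$ are $f$-nef, the sheaves $\Oh_Y(-D)$ and $\Oh_Y(K-D)$ have no higher direct images.

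The inclusion $f_*\Oh_Y(K-D)\subset\Oh_V(K_V-D_V)$ has cokernel of finite length. This is clear if $f(E)$ is a point. If $f(E)$ is a curve, then $V$ is smooth at its generic point and $K-D=f^*(K_V-D_V)+(1-\mu)E$, so the inclusion is an equality there. Hence $\chi(K-D)\le\chi(K_V-D_V)$.

In the first part $-D=\lfloor-f^*D_V\rfloor$, so $f_*\Oh_Y(-D)=\Oh_V(-D_V)$ and $\chi(-D)=\chi(-D_V)$. In the second, $f_*\Oh_Y(-E)$ is the ideal of a reduced point or an integral curve, so $\chi(-E)\ge0$, while $\chi(K-E)\le\chi(K_V)=-1$. Both statements now follow from the last expression in (\ref{eq!psi}).
\end{pf}

\subsection{The program of an effective divisor}\label{sec!program}
We call $Y$ a \emph{weak Fano $3$-fold} if, in addition to our standing assumptions, $H$ is nef and big. We write $Y\to\Ybar$ for the morphism to the anticanonical model, and call $Y$ \emph{small} if this morphism contracts no divisor. For instance, a $\QQ$-factorialisation of a Fano $3$-fold is a small weak Fano $3$-fold. By vanishing, on any weak Fano $3$-fold
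\begin{equation}\label{eq!psiH}\psi(H)=h^0(H)-1.\end{equation}

A weak Fano $3$-fold is of Fano type. On a $\QQ$-factorial variety of Fano type we can run a terminating minimal model program for any divisor \cite[Corollary~1.3.2]{BCHM}, and all the resulting models are of Fano type. On each of them, nef divisors are semiample and have no higher cohomology.

Let $G$ be an effective divisor on a weak Fano $3$-fold $Y$, none of whose components is contracted by $Y\to\Ybar$. The \emph{$G$-program} means the following choice of minimal model program for $G$. We keep the letters $G$ and $H$ for their images on each model.

First run the program for $G$ over $\Ybar$. A divisorial step would contract a component of $G$, so every step is a flop. At the end $G+sH$ is nef for large $s$. Now continue with scaling of $H$. At each step there is an $s>0$ such that $G+sH$ is nef, and the contracted ray $R$ satisfies
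\[G\cdot R<0,\quad (G+sH)\cdot R=0.\]
Thus $H\cdot R>0$, and the step is a $K$-negative flip or divisorial contraction. In particular all the models have $\QQ$-factorial terminal singularities. Since $G$ is effective, the program ends on a model where $G$ is nef, possibly zero.

\section{Finding the K3 surface}\label{sec!K3}
Here we prove Main Theorem~\ref{thm!main}. To follow $\psi$ through a $G$-program we still have to control the small steps. This is done by the next theorem, whose proof is postponed to Sections~\ref{sec!genposition} and~\ref{sec!pfflip}.

\begin{thm}\label{thm!flip}
Let $Y\dashrightarrow Y^+$ be the flip or flop of an extremal ray $R$ with $K\cdot R\le0$, on a projective $3$-fold with $\QQ$-factorial terminal singularities. Then for every divisor $D$, with strict transform $D^+$,
\[\psi(D)\ge\psi(D^+).\]
\end{thm}

Note that no condition is imposed on the sign of $D\cdot R$. The theorem has the following consequence.

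\begin{thm}\label{thm!irred}
Let $Y$ be a small weak Fano $3$-fold with $|H|\ne\emptyset$. Then the general member of $|H|$ is irreducible and reduced.
\end{thm}
\begin{pf}
Put $h=h^0(H)$, and suppose that the general member $D\in|H|$ is not a prime divisor. We show that $\psi(H)\ge h$, which contradicts (\ref{eq!psiH}).

\medskip\noindent\emph{Step 1. Every prime component $E$ of $D$ satisfies $\psi(E)\ge h^0(E)$.}

Run the $E$-program. The only divisor it can contract is $E$. The small steps preserve $h^0(E)$, and by Theorem~\ref{thm!flip} they do not increase $\psi(E)$. If $E$ is eventually contracted, then $h^0(E)=1$ and Lemma~\ref{lem!div} gives the claim.

Otherwise we may compute on the last model, where $E$ is nef and so $\chi(E)=h^0(E)$. As $K+E\sim-(D-E)$ and $D\ne E$, we have
\[h^2(\Oh_E)=h^3(-E)=h^0(K+E)=0.\]
Hence $\chi(-E)=1-\chi(\Oh_E)=h^1(\Oh_E)\ge0$, and the claim follows from (\ref{eq!psi}).

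\medskip\noindent\emph{Step 2. The case when $D$ is reduced.}

Write $D=D_1+\dots+D_m$ with $m\ge2$. Since $Y$ is small, a general surface in $|nH|$, for $n$ large and divisible, is smooth and meets every $D_i$, and $H$ is ample on it. The restriction of $D$ to this surface is therefore connected. So we can order the components in such a way that $H\cdot(D_1+\dots+D_j)\cdot D_{j+1}>0$ for all $j<m$. By Lemma~\ref{lem!sum} and Step~1,
\[\psi(H)\ge1+\sum_{i=1}^m\bigl(h^0(D_i)-1\bigr).\]

The sum is at least $h-1$. This is trivial if $h=1$. If $h\ge2$, Bertini's theorem leaves two possibilities for the moving part of $D$. Either it is a single component $D_i$, and then $h^0(D_i)=h$. Or it consists of $n$ members of a pencil, which is rational because $h^1(\Oh_Y)=0$. Then $h\le n+1$, and each of these members has $h^0\ge2$. Thus $\psi(H)\ge h$.

\medskip\noindent\emph{Step 3. The case when $D$ is not reduced.}

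Let $E$ be a component of $D$ of maximal multiplicity $k\ge2$, and put $G=D-E$. By Bertini's theorem $E$ is a fixed component of $|H|$, so $h^0(G)=h$. We have
\begin{equation}\label{eq!G}
G\sim_\QQ\Bigl(1-\frac1k\Bigr)H+\Theta,\quad\text{where }\Theta=\frac1kD-E.
\end{equation}
The $\QQ$-divisor $\Theta$ has coefficients in $[0,1]$ and does not involve $E$. Hence $G$ is big, and $H\cdot E\cdot G\ge(1-\frac1k)H^2\cdot E>0$ because $Y$ is small.

Run the $G$-program; the relation (\ref{eq!G}) persists on every model. Suppose that a step $f$, with ray $R$, contracts a divisor $E'$. Write $G=f^*f_*G+\mu E'$, so that $\mu>0$. Let $\delta$ be the coefficient of $E'$ in $\Theta$. We have $H\cdot R>0$, and prime divisors other than $E'$ are nonnegative on $R$, so
\[\mu E'\cdot R=G\cdot R>\delta E'\cdot R.\]
Since $E'\cdot R<0$, this gives $0<\mu<\delta\le1$. Thus $E'\ne E$, and Lemma~\ref{lem!div} applies to $G$. Together with Theorem~\ref{thm!flip}, this shows that no step increases $\psi(G)$.

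On the last model $G$ is nef and big, and $E$ has not been contracted. There $\chi(G)=h^0(G)=h$ and $\chi(K+G)=h^0(K+G)=h^0(-E)=0$. It follows that $\psi(G)\ge h$ on $Y$. Finally, by Lemma~\ref{lem!sum} and Step~1, $\psi(H)\ge\psi(G)+\psi(E)-1\ge h$.
\end{pf}

\begin{pfthm}
Theorem~\ref{thm!irred}, applied to a $\QQ$-factorialisation of $X$, shows that the general elephant is irreducible and reduced. This proves (II). From now on $h^0(-K_X)\ge2$, so that $M=|{-}K_X|$ has no fixed component. Following Alexeev \cite{Al}, we treat $M$ as a boundary and extract divisors at its canonical threshold.

Let $g\colon W\to X$ be a log resolution of $M$, and write
\[K_W=g^*K_X+\sum a_iE_i,\quad g^*M=M_W+\sum m_iE_i,\]
where $M_W$ is free and the $E_i$ are the exceptional divisors. Then $a_i>0$, and $m_i-a_i$ is an integer because $K_X+M\sim0$. We claim that
\begin{equation}\label{eq!canonical}m_i\le a_i\quad\text{for all }i.\end{equation}

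Suppose not. Then $c=\min\{a_i/m_i:m_i>0\}$ satisfies $0<c<1$. Call $E_i$ \emph{critical} if $a_i=cm_i$. For $n$ large and divisible, take general members $S_1,\dots,S_n\in M$ and $N\in|{-}nK_X|$, and put
\[\Delta=\frac cn(S_1+\dots+S_n)+\frac{1-c}nN.\]
Then $(X,\Delta)$ is klt and $K_X+\Delta\sim_\QQ0$. The critical divisors have discrepancy $0$ for this pair. All other exceptional divisors over $X$ have positive discrepancy, since the coefficients of $\Delta$ are small.

By a \emph{critical model} we mean a weak Fano $3$-fold $Y$ with a birational contraction $\pi\colon Y\dashrightarrow X$, whose exceptional divisors form a nonempty set of critical divisors. Recall that $Y$ is required to be $\QQ$-factorial and terminal.

\medskip\noindent\emph{A critical model exists.}
By \cite[Corollary~1.4.3]{BCHM} there is a projective birational morphism $Y_0\to X$, with $Y_0$ $\QQ$-factorial, which extracts exactly the critical divisors. Let $\Delta_0$ be the strict transform of $\Delta$. The pair $(Y_0,\Delta_0)$ is terminal and klt, $\Delta_0$ is big and $K_{Y_0}+\Delta_0\sim_\QQ0$. So $Y_0$ is of Fano type, and we may run a minimal model program for $-K_{Y_0}\sim_\QQ\Delta_0$.

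This program contracts no divisor, because the components of $\Delta_0$ move. It preserves all discrepancies of the pair, because $K_{Y_0}+\Delta_0\sim_\QQ0$. It therefore ends on a terminal $3$-fold with $-K$ nef and big, which is a critical model.

\medskip\noindent\emph{No critical model is small.}
On a critical model $Y$, push forward the relations on $W$ to get
\[H\sim M_Y+F,\qquad H\sim_\QQ cM_Y+\frac{1-c}nN_Y.\]
Here $M_Y$ and $N_Y$ are strict transforms, and $F=\sum(m_i-a_i)E_i$, summed over the $\pi$-exceptional divisors, is effective and nonzero. Since $h^0(H)\le h^0(-K_X)$, the first relation gives $|H|=M_Y+F$. Every member of $|H|$ is thus reducible, and $Y$ is not small by Theorem~\ref{thm!irred}.

\medskip\noindent\emph{The contradiction.}
Choose a critical model $Y$ with as few $\pi$-exceptional divisors as possible. The system $M_Y$ has no fixed component and $N$ is very ample on $X$. So the second relation above shows that every divisor contracted by $Y\to\Ybar$ is $\pi$-exceptional. As $Y$ is not small, there is such a divisor, say $E_1$.

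If $Y\to\Ybar$ contracted all the $\pi$-exceptional divisors, then $\Ybar$ and $X$ would be isomorphic in codimension $1$. They would then be isomorphic, since $-K$ is ample on both. But $Y\to\Ybar$ is crepant, whereas $a_1>0$. Hence some $\pi$-exceptional divisor $E_2$ is not contracted by $Y\to\Ybar$.

Run the $E_2$-program. No multiple of $E_2$ moves, so the program can only end by contracting $E_2$, say onto $Y_1$. At that step $E_2+sH$ is nef and trivial on the ray, for some $s>0$. It is therefore the pullback of $-sK_{Y_1}$, and $Y_1$ is a weak Fano $3$-fold. Since $E_1$ survives on $Y_1$, this is a critical model with fewer exceptional divisors than $Y$. This contradiction proves (\ref{eq!canonical}).

\medskip
Now let $S\in M$ be general. Its strict transform $S_W$ is smooth, has normal crossings with the $E_i$, and satisfies
\[K_W+S_W=g^*(K_X+S)+\sum(a_i-m_i)E_i.\]
By (\ref{eq!canonical}) the pair $(X,S)$ is plt, so $S$ is normal \cite[5.51]{KM98}. As $X$ has isolated singularities, adjunction gives $K_S\sim0$. Restricting the formula to $S_W$ shows that $S$ has canonical, that is, Du Val singularities. Finally $H^1(\Oh_S)=0$ because $H^1(\Oh_X)=H^2(K_X)=0$. So $S$ is a K3 surface.
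\end{pfthm}

\begin{rmk}\label{rmk!sharp}\rm
Neither hypothesis of (I) can be dropped. Counterexamples with $h^0(-K_X)=1$ are given in \cite[4.8.3]{ABR} and \cite{Sa}. For instance, the quasismooth Fano $3$-fold
\[(x^{15}+xy^7+z^5+u^3+v^3=0)\subset\PP(1,2,3,5,5)\]
has the single elephant $x=0$. Its singularity $(z^5+u^3+v^3=0)/{\pm1}$ at the $y$-point is not Du Val. The space $\PP(1,5,6,8)$ has canonical singularities and a moving anticanonical system, but its general elephant is not a K3 surface \cite{CG}.
\end{rmk}

\subsection{General position of flipping curves}\label{sec!genposition}
Theorem~\ref{thm!flip} is easy if, near the exceptional curves, there is an elephant containing none of them. Such an elephant need not exist, but we now show that it does after a general deformation of a neighbourhood of the curves. The method of deforming such neighbourhoods is due to Mori \cite{Mo}. A related result is that extremal neighbourhoods of type k2A deform to type k1A \cite{HTU}.

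Let $f\colon Y\to Z$ be the contraction of the ray $R$ in Theorem~\ref{thm!flip}, and let $f^+\colon Y^+\to Z$ be its flip or flop. Fix an $f$-ample Cartier divisor $L$, a divisor $D$, and a point $z\in Z$ whose fibre $C$ is a curve. In this subsection we replace $Z$ by a small Stein neighbourhood of $z$, and $Y$, $Y^+$ by its preimages, shrinking them when needed. Since $f$ came from an extremal ray, each of $D$ and $K$ is now $\QQ$-linearly equivalent to a rational multiple of $L$.

We use three known facts.
\begin{itemize}
\item[(a)] We have $R^1f_*\Oh_Y=0$. Consequently the components of $C$ are smooth rational curves, and a line bundle near $C$ is determined by its degrees on them \cite[\S1]{Mo}.
\item[(b)] Let $\sY\to B$ be a flat deformation of the germ $(Y,C)$. After shrinking, $f$ extends to a contraction $F\colon\sY\to\sZ$ over $B$. Moreover $f^+$ extends to $F^+\colon\sY^+\to\sZ$, where $\sY^+$ is flat over $B$ and its fibres are the flips, respectively flops, of the $f_b\colon Y_b\to Z_b$. See \cite[(11.4), (11.7), (11.10)]{KM92}.
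\item[(c)] The germ of a terminal $3$-fold singularity has an anticanonical divisor $S$ with at worst Du Val singularities \cite[(6.4)]{YPG}. The pair formed with $S$ is plt by inversion of adjunction \cite[5.50]{KM98}, and so canonical because $K+S$ is Cartier.
\end{itemize}

Choose a resolution $\nu\colon Y'\to Y$ which is an isomorphism over the smooth locus, and such that $\nu^*\Oh_Y(-K)/\text{torsion}$ is invertible. Put $\sT=\nu_*T_{Y'}$. This coherent sheaf is the tangent bundle away from the singular points, and $H^1(Y,\sT)$ is finite dimensional.

We realise all of $H^1(Y,\sT)$ by regluing. Around a general point of each component of $C$ take a polydisc with coordinates $u,v,w$, in which $C$ is the $w$-axis. The discs $w=0$ form an $f$-ample divisor $P$, so $H^1(Y,\sT(nP))=0$ for large $n$. Therefore a basis of $H^1(Y,\sT)$ is represented by vector fields $\xi_1,\dots,\xi_d$ on the union of the polydiscs, with poles along $P$. For $b$ in a small ball $B\subset\CC^d$, cut out smaller polydiscs and glue them back, over a neighbourhood of a circle $|w|=\text{const}$, by the time one flow of $\sum b_j\xi_j$.

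The result is a deformation $\sY\to B$ of $(Y,C)$ which is a product near every point. The gluing takes place away from the singular points, so $\nu$ extends to a simultaneous resolution $\sY'\to\sY$. The sheaves $\Oh_Y(D)$ and $\Oh_Y(L)$ are trivial on the polydiscs, so they extend to sheaves $\Oh_\sY(\sD)$ and $\Oh_\sY(\sL)$ which are locally pulled back from $Y$.

\begin{prop}\label{prop!general}
Let $b\in B$ lie outside a certain proper analytic subset. Then near each connected component of the exceptional locus of $f_b$, there is a member of $|{-}K_{Y_b}|$ containing no exceptional curve.
\end{prop}
\begin{pf}
Put $\sT_b=\nu_*T_{Y'_b}$. By construction, the Kodaira--Spencer map of $\sY'\to B$ at $b$ factors through a map
\[\kappa_b\colon T_bB\to H^1(Y_b,\sT_b),\]
and $\kappa_0$ is surjective. The fibres of $F$ have dimension at most $1$, so $R^1F_*$ commutes with base change. The targets of the $\kappa_b$ are thus the fibres of a coherent $\Oh_B$-module, and the $\kappa_b$ come from a homomorphism to this module. After shrinking $B$, every $\kappa_b$ is surjective by Nakayama's lemma.

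The strict transform in $\sY'$ of the exceptional locus of $F$ is proper over $B$. Outside a proper analytic subset of $B$, its normalisation is a smooth family of curves. Take $b$ outside this subset. Let $\Gamma\subset Y_b$ be an irreducible exceptional curve, with strict transform $\Gamma'\cong\PP^1$ in $Y_b'$ and normal bundle $N_{\Gamma'}$. Then $\Gamma'$ deforms with $Y_b'$ in every direction of $B$, so the composite
\[T_bB\xrightarrow{\ \kappa_b\ }H^1(Y_b,\sT_b)\longrightarrow H^1(\Gamma',N_{\Gamma'})\]
is zero.

On the other hand, the second arrow is induced by $\sT_b\to\nu_*N_{\Gamma'}$, whose cokernel has finite length. Since $H^2$ of every coherent sheaf on $Y_b$ vanishes, this arrow is surjective. Thus $H^1(\Gamma',N_{\Gamma'})=0$, and
\begin{equation}\label{eq!degree}-K_{Y_b'}\cdot\Gamma'=\chi(N_{\Gamma'})\ge0.\end{equation}

At each singular point $p$ of $Y_b$ on the exceptional locus, take a finite dimensional space of local sections which generates $\Oh(-K)$ and contains the section given by (c). Let $S_p$ be the divisor of a general element. It is empty if $p$ is Gorenstein. By the choice of $\nu$, the strict transform $S_p'$ misses the finitely many points of the curves $\Gamma'$ lying over $p$. So, on a small enough neighbourhood of the exceptional locus, $S_p$ is a closed divisor meeting that locus at most in $p$, and $S_p'$ is disjoint from every $\Gamma'$.

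Along each $\nu$-exceptional divisor, the multiplicity of $S_p$ is at most that of the divisor in (c). Hence
\[K_{Y'_b}+\sum S_p'=\nu^*\Bigl(K_{Y_b}+\sum S_p\Bigr)+E\]
with $E$ effective and $\nu$-exceptional. By (\ref{eq!degree}), the Cartier divisor $-K_{Y_b}-\sum S_p$ has nonnegative degree on every $\Gamma$. By (a), applied to $f_b$, it is linearly equivalent to a sum of discs transverse to the exceptional curves. Adding these discs to $\sum S_p$ gives the required divisor.
\end{pf}

\subsection{Proof of Theorem~\ref{thm!flip}}\label{sec!pfflip}
Since $f$ and $f^+$ are small, $f_*\Oh_Y(D)=f^+_*\Oh_{Y^+}(D^+)$. By the Leray spectral sequence, $\chi(D)-\chi(D^+)$ is the sum over $z\in Z$ of the local numbers
\[e(D)=\length R^1f^+_*\Oh_{Y^+}(D^+)-\length R^1f_*\Oh_Y(D).\]
It is therefore enough to prove that
\begin{equation}\label{eq!e}e(D)\ge e(D+K)\end{equation}
in the local situation of Section~\ref{sec!genposition}. We show that both sides are constant in the family constructed there, and then check (\ref{eq!e}) on a general fibre. On the fibre over $b$, the number $e(D_b)$ is summed over all points of $Z_b$.

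\medskip\noindent\emph{Invariance.}
Restrict $\sY$ and $\sY^+$ to a disc through $0\in B$ which contains points as in Proposition~\ref{prop!general}. We have $R^1F_*\Oh_\sY=0$ by (a) and Nakayama's lemma. So a line bundle on $\sY$ with degree $0$ on each component of $C$ is trivial near $C$. Hence $\sD$ and $K_\sY$ are still $\QQ$-linearly equivalent to multiples of $\sL$, and their strict transforms $\sD^+$ and $K_{\sY^+}$ are $\QQ$-Cartier.

The fibres of $\sY$ and $\sY^+$ are terminal, so the total spaces are klt by inversion of adjunction. Thus $\Oh_\sY(\sD)$ and $\Oh_{\sY^+}(\sD^+)$ are Cohen--Macaulay. Their restrictions to the fibres over $b$ are therefore the reflexive sheaves $\Oh(D_b)$ and $\Oh(D_b^+)$.

The sheaf $R^1F_*\Oh_\sY(\sD)$ has support finite over the disc. Regard it as a coherent sheaf on the disc, of rank $\rho$ say. If $\tau$ is a local parameter at $b$, there is an exact sequence
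\[F_*\Oh(\sD)\xrightarrow{\alpha}f_{b*}\Oh(D_b)\to R^1F_*\Oh(\sD)\xrightarrow{\tau}R^1F_*\Oh(\sD)\to R^1f_{b*}\Oh(D_b)\to0.\]
It gives
\[\length R^1f_{b*}\Oh(D_b)=\rho+\length\operatorname{coker}\alpha.\]
The same holds on $\sY^+$, with a rank $\rho^+$. The map $\alpha$ is the same on both sides, because all the contractions involved are small. Thus $e(D_b)=\rho^+-\rho$ is independent of $b$. The argument applies equally to $\sD+K_\sY$.

\medskip\noindent\emph{The general fibre.}
By Proposition~\ref{prop!general} we may now assume that there is a section $t\in H^0(Y,-K)$ whose divisor contains no component of $C$. We can also view $t$ as a section on $Y^+$. Put
\[\sG=\Oh_Y(D)/t\Oh_Y(D+K),\quad \sG^+=\Oh_{Y^+}(D^+)/t\Oh_{Y^+}(D^++K_{Y^+}).\]
These sheaves are Cohen--Macaulay of pure dimension $2$, or zero. Their direct images on $Z$ both contain
\[\sF=f_*\Oh_Y(D)/tf_*\Oh_Y(D+K),\]
and agree with it away from $z$.

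The support of $\sG$ is finite over $Z$. So $R^1f_*\sG=0$, and $f_*\sG$ has depth at least $2$ at $z$. The depth condition means that $f_*\sG=j_*j^*\sF$, where $j$ is the inclusion of $Z\setminus\{z\}$. The sheaf $f^+_*\sG^+$ has no sections supported at $z$, because $\sG^+$ has none supported on a curve. Therefore
\[\sF\subset f^+_*\sG^+\subset f_*\sG.\]
Now count lengths in the exact sequence
\[0\to f_*\sG/\sF\to R^1f_*\Oh_Y(D+K)\to R^1f_*\Oh_Y(D)\to R^1f_*\sG\to0\]
and in its analogue for $Y^+$. Subtracting the two, we obtain
\[e(D)-e(D+K)=\length\bigl(f_*\sG/f^+_*\sG^+\bigr)+\length R^1f^+_*\sG^+\ge0.\]
This proves (\ref{eq!e}), and with it Theorem~\ref{thm!flip}.\hfill$\square$

\section{Graded rings and baskets}\label{sec!applications}
We finish by proving Corollary~\ref{cor!main}. Let $X$ be a Fano $3$-fold with $h^0(-K_X)\ge2$, and let $S=(x=0)$ be a K3 elephant, polarised by $A=-K_X|_S$.

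\begin{pf}
(1) The sheaves $\Oh_X(-nK_X)$ are Cohen--Macaulay, so they restrict on $S$ to the reflexive sheaves $\Oh_S(nA)$. Since $H^1(X,-nK_X)=0$ for $n\ge0$, we get $R(S,A)=R(X,-K_X)/(x)$.

(2) Sano \cite[Theorem~1.3]{Sa} proves that if a Fano $3$-fold has an elephant with isolated singularities, then the pair deforms to $(X_t,S_t)$, where $X_t$ has only quotient singularities and $S_t$ is a Du Val elephant. Apply this to $(X,S)$. The singular points of $X_t$ form the basket of $X$.

At a point of index $r$, the restriction of $K_{X_t}$ has order $r$ in the local class group of $S_t$, because a Cohen--Macaulay divisorial sheaf whose restriction is invertible is itself invertible. By the ADE classification, this point of $S_t$ has at least $r-1$ exceptional curves in its minimal resolution. A projective K3 surface has Picard number at most $20$, so $1+\sum(r-1)\le20$.

(3) The hypothesis on divisors passes to a very general $X_t$. Indeed, after a base change, a Weil divisor on $X_t$ extends to the total space of the deformation. The extension is $\QQ$-Cartier by \cite[\S12.1]{KM92}, since $X$ is $\QQ$-factorial and terminal. It is numerically an integer multiple of the canonical class on $X$, and hence on $X_t$.

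Thus $X_t$ is a non-Gorenstein Fano $3$-fold with quotient singularities and a Du Val elephant, whose anticanonical class generates the divisors modulo numerical equivalence. Takagi's theorem \cite{T2} states that such a $3$-fold has $h^0(-K)\le10$. Finally $h^0(-K_X)=h^0(-K_{X_t})$, since both are Euler characteristics.
\end{pf}

For example, the Hilbert series with $h^0(-K)=2$ and basket $\{\frac1{21}(1,5,16)\}$ has $-K^3=\frac{26}{21}$ and $-K\cdot c_2=\frac{64}{21}$. It passes the numerical tests of \cite{BKR}, but by (2) it belongs to no Fano $3$-fold with terminal singularities.

Our results leave open the case $h^0(-K_X)=1$ of the conjecture in \cite[4.8.3]{ABR}, that some deformation of $X$ has a K3 elephant. By Main Theorem~\ref{thm!main} and Sano's theorem, what remains is the case where the unique elephant is irreducible and reduced but not normal.

\end{document}
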